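# A fractional Kolmogorov–Sinai entropy vanishing on shadowed and loosely Bernoulli systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<\alpha\le1$ we define an invariant $h_\alpha$ of probability-preserving systems, $h_1$ being the Kolmogorov–Sinai entropy. For $\alpha<1$ it distinguishes systems of zero entropy. Unlike slow entropy, it is both subadditive under joinings and subject to an exact Abramov formula, $h_\alpha(T_A)=\mu(A)^{-\alpha}h_\alpha(T)$. It vanishes on Buzzi's shadowed systems, on loosely Bernoulli systems of zero entropy, and on everything built from them by joinings, inducing and distal extensions. Each $h_\alpha$ has a Pinsker factor with the classical product and disjointness properties. On the orthocomplement of this factor, spectral measures vanish on sets of zero $\alpha$-dimensional Hausdorff measure. We compute this factor for all Gaussian systems. Their critical exponent is the Hausdorff dimension of the spectral measure.

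## 1. Introduction

J. Buzzi [Bu] introduced the shadowed systems, a generalization of rank one arising from piecewise monotonic maps. He showed that shadowing neither implies nor follows from the loosely Bernoulli (L.B.) property. Both properties describe systems that are very simple among those of zero entropy, but for different reasons. Shadowing is a statement about the Hamming distance $\bar d$ between names, while the L.B. property is a statement about time changes.

This article constructs an entropy that accounts for both. Much of the strength of the usual entropy comes from its behaviour under two operations, joining and inducing. The known subexponential invariants lose control of one or the other (see 1.3). We show that both can be kept at every scale $n^\alpha$. The Pinsker factor, its disjointness property and its relation to the spectrum then carry over to zero entropy, with Hausdorff measure in place of Lebesgue measure.

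### 1.1. Definition of the entropy

A *system* is an automorphism $T$ of a Lebesgue probability space $(X,\mathcal B,\mu)$, not necessarily ergodic. Partitions are finite and measurable, and $P_t(x)$ is the atom of $P$ containing $T^tx$. Intervals are intervals of integers, and logarithms are in base $2$. Fix $0<\alpha\le1$.

We describe an orbit by writing labels on time intervals of many different lengths. To guess the symbol at time $t$, one may read only the labels on intervals containing $t$.

**Definition (1.1).** An **annotation** of length $N$ and order $m$ is a family $\mathcal U=(U_J)$ of discrete random variables, its **labels**, indexed by the intervals $J\subset[0,N)$ with $|J|\ge m$. They are defined on $X\times[0,1]$ with the measure $\mu\otimes\mathrm{Leb}$. The **view** at time $t$ is $\mathcal U(t)=(U_J)_{J\ni t}$, and
$$\operatorname{cost}(\mathcal U)=\frac1N\sum_J|J|^{1-\alpha}H(U_J).$$
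We say that $\mathcal U$ **describes $P$ within $\epsilon$** if there are functions $D_t$ such that
$$\frac1N\sum_{t=0}^{N-1}\mathbb P\big(D_t(\mathcal U(t))\ne P_t\big)\le\epsilon .$$

**Definition (1.2).** The **$\alpha$-entropy** is $h_\alpha(T)=\sup_Ph_\alpha(T,P)$, where
$$h_\alpha(T,P)=\sup_{\epsilon>0,\ m\ge1}\ \inf\{\operatorname{cost}(\mathcal U):\ \mathcal U\text{ has order }m\text{ and describes }P\text{ within }\epsilon\}.$$
The infimum is over all lengths $N\ge m$. The **dimension** of $T$ is $\dim T=\inf\{\alpha:h_\alpha(T)=0\}$, taken to be $1$ if this set is empty.

**Remark (1.3).** Writing $b$ bits on each interval of a grid of mesh $n$ costs $b/n^\alpha$, and the costs of different meshes add up. So $h_\alpha$ is related to the counting of names of a single length as Hausdorff measure is related to box counting.

The factor $[0,1]$ only supplies randomness. Labels may equally be defined on any probability space carrying a point $x$ of law $\mu$. In particular, $h_\alpha(T,P)$ depends only on the law of the process $(P_t)$.

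Recall the definition from [Bu]. Let $P$ be a generating partition and $\Sigma\subset P^{\mathbb N}$. The system is *$(P,\Sigma)$-shadowed* if, for almost every $x$, there are arbitrarily large $a,b$ such that $P_{-a}(x)\dots P_b(x)$ is a prefix of an element of $\Sigma$. It is *shadowed* if this holds for some $P$ and some one-point set $\Sigma$. We write $\Sigma_n$ for the set of prefixes of length $n$.

### 1.2. Results

**Theorem A.** *Let $0<\alpha\le1$.*

1. *$h_1$ is the Kolmogorov–Sinai entropy. If $h_\alpha(T)<\infty$, then $h_\beta(T)=0$ for $\alpha<\beta\le1$.*
2. *$h_\alpha(T)=h_\alpha(T,P)$ for every generating partition $P$. The invariant $h_\alpha$ does not increase under factors, is continuous under inverse limits and is subadditive under countable joinings. Moreover $h_\alpha(T^k)=k^\alpha h_\alpha(T)$ for $k\ge1$.*
3. *If $T$ is ergodic and $(P,\Sigma)$-shadowed, then $h_\alpha(T)\le\limsup_n n^{-\alpha}\log\#\Sigma_n$.*
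4. *If $T$ is ergodic and $\mu(A)>0$, the induced map satisfies*
$$h_\alpha(T_A)=\frac{h_\alpha(T)}{\mu(A)^\alpha}.$$
*Every ergodic distal extension of $T$ has the same $\alpha$-entropy as $T$.*
5. *Every number in $(0,\infty)$ is the $\alpha$-entropy of an ergodic system.*

For $\alpha=1$, part 3 is the entropy bound recalled in [Bu, §1.2]. By parts 2 and 4, the dimension is an invariant of Kakutani equivalence, and the dimension of a countable joining is the supremum of the dimensions of its components.

**The Pinsker factor.** Put $\Pi_\alpha(T)=\{A\in\mathcal B:h_\alpha(T,\{A,X\setminus A\})=0\}$.

**Theorem B.**

1. *$\Pi_\alpha(T)$ is an invariant $\sigma$-algebra. It is the largest factor of zero $\alpha$-entropy.*
2. *In every joining of $T$ with a system $S$, conditional expectation onto $\mathcal B$ maps $L^2(\Pi_\alpha(S))$ into $L^2(\Pi_\alpha(T))$. In particular, $\Pi_\alpha(T)$ is trivial if and only if $T$ is disjoint from all systems of zero $\alpha$-entropy.*
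3. *$\Pi_\alpha(T\times S)=\Pi_\alpha(T)\otimes\Pi_\alpha(S)$.*

**Link with the spectrum.** A finite measure $\sigma$ on $\mathbb R/\mathbb Z$ is *$\alpha$-singular* if it is carried by a Borel set of zero $\alpha$-dimensional Hausdorff measure. It is *$\alpha$-continuous* if it vanishes on all such sets. There is a unique decomposition $\sigma=\sigma_{\alpha s}+\sigma_{\alpha c}$ into measures of these two kinds [RT, La]. Put $\dim_H\sigma=\inf\{\dim_HE:\sigma(E^c)=0\}$.

For $\sigma$ symmetric and non-atomic, $G_\sigma$ is the shift of the real centred stationary Gaussian process with spectral measure $\sigma$. It is ergodic, and $G_\sigma=G_{\sigma_{\alpha s}}\times G_{\sigma_{\alpha c}}$.

**Theorem C.**

1. *In every system, every function orthogonal to $L^2(\Pi_\alpha(T))$ has an $\alpha$-continuous spectral measure.*
2. *$\Pi_\alpha(G_\sigma)$ is exactly the factor $G_{\sigma_{\alpha s}}$. In particular, $\dim G_\sigma=\dim_H\sigma$.*

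For $\alpha=1$ these statements are classical: the first is contained in the Rokhlin–Sinai theorem [RS], and the second goes back to Pinsker.

**Consequences.** The next two statements do not mention the new invariant.

**Corollary (1.4).** *Let $\mathcal C$ be the smallest class that contains the ergodic shadowed systems and the L.B. systems of zero entropy, and is closed under factors, countable joinings and, among ergodic systems, Kakutani equivalence and distal extensions. If $\sigma$ is $\alpha$-continuous for some $\alpha>0$, then $G_\sigma$ is disjoint from every system in $\mathcal C$.*

*Proof.* Shadowed systems have dimension zero by A(3). They include the irrational rotations and all systems of finite or local rank [Bu]. An aperiodic L.B. system of zero entropy is Kakutani equivalent to an irrational rotation [Ka, ORW], and periodic systems have rank one. By A(2) and A(4), every system in $\mathcal C$ has dimension zero. Now apply C(2) and B(2). ∎

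For example, let $\sigma$ be the middle-third Cantor measure. Then $G_\sigma$ has zero entropy and dimension $\log2/\log3$, and it is disjoint from all of $\mathcal C$. This is a strong form of the natural non-shadowed system asked for in [Bu].

**Corollary (1.5).** *If $G_\sigma$ and $G_{\sigma'}$ are Kakutani equivalent, then $\dim_H\sigma=\dim_H\sigma'$. Every system Kakutani equivalent to $G_\sigma$ has a maximal spectral type of Hausdorff dimension at least $\dim_H\sigma$.*

This is immediate from A(4) and Theorem C. In the opposite direction there is no obstruction: every ergodic aperiodic system induces one with countable Lebesgue spectrum [AFT].

We do not settle the following questions.

PROBLEM: Is $h_\alpha(T\times S)=h_\alpha(T)+h_\alpha(S)$ when $\alpha<1$? We prove only the inequality $\le$, together with B(3).

PROBLEM: Is there a system of zero entropy all of whose induced maps have an absolutely continuous spectral component? Corollary (1.5) forces dimension one, but not absolute continuity.

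### 1.3. Earlier invariants

The closest invariants count $\bar d$-balls of names of one length. They are the slow entropy of Katok and Thouvenot [KT], Ferenczi's complexity [Fe] and the entropy dimension of Ferenczi and Park [FP]. The survey [KKW] covers these and the scaled entropy of Zhao and Pesin. Dou, Huang and Park [DHP] construct dimension $\sigma$-algebras and prove a disjointness theorem for their entropy dimension. They also ask for a Pinsker algebra attached to an $\alpha$-entropy.

Such counts are not Kakutani invariant. L.B. systems can have complexity of any polynomial order [Bu, (5.1)]. Even rank one systems can have infinite upper slow entropy at any prescribed subexponential scale [Ad]; see also [BKW]. Ratner's invariant [Ra] uses the distance $\bar f$ and is Kakutani invariant. It is not subadditive, since it vanishes for the horocycle flow but not for its square. De la Rue [dR] showed that a Gaussian system of zero entropy may or may not be L.B.

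Three ideas are borrowed. Codes using blocks of many lengths occur in data compression with random access [TBW]. Averaging over conditionally independent copies, as in section 4, is a standard device for joinings; see [LPT]. Lemma (6.2) adapts to a tree of conditionings Lehec's proof of the Brascamp–Lieb inequality [Le].

### 1.4. Plan of the article

Section 2 proves A(1)–(3) and allows the intervals to depend on the point. Section 3 uses this freedom to prove A(4). Section 4 proves Theorem B and C(1). The last two sections contain the lower bounds: an explicit example giving A(5) in section 5, and the Gaussian systems in section 6.

## 2. Operations on annotations

### 2.1. First properties

We use four operations.

- *Merging.* Two annotations of the same length can be joined label by label. The cost is at most the sum of the costs.
- *Repeating.* Writing $U_J(T^{jN}x,\omega)$ on $J+jN$, for $0\le j<k$, gives an annotation of length $kN$ with the same cost and error. So any two annotations can be given the same length.
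- *Enlarging.* Each label can be moved to an interval $J^*\supset J$ with $J^*\subset[0,N)$ and $|J^*|\le\lambda|J|$. Views can only grow, and the cost is multiplied by at most $\lambda$.
- *Truncating.* Identifying all but finitely many values of each label does not raise the cost, and changes the probability of error arbitrarily little. So a partition can always be described by finite-valued labels.

Write $H_2$ for the binary entropy function. If $\mathcal U$ describes $P$ within $\epsilon\le1/2$, Fano's inequality and concavity give
$$\frac1N\sum_{t<N}H(P_t\mid\mathcal U(t))\le H_2(\epsilon)+\epsilon\log\#P. \tag{2.1}$$
A single label on $[0,N)$, containing the whole name, gives
$$h_\alpha(T,P)\le\liminf_N N^{-\alpha}H(P_0,\dots,P_{N-1}). \tag{2.2}$$

*Proof of A(1).* By (2.2), $h_1(T,P)\le h(T,P)$. Conversely,
$$Nh(T,P)\le H(P_0,\dots,P_{N-1})\le\sum_JH(U_J)+\sum_tH(P_t\mid\mathcal U(t)),$$
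and (2.1) gives the reverse inequality. Finally, for an annotation of order $m$, the cost with exponent $\beta$ is at most $m^{\alpha-\beta}$ times the cost with exponent $\alpha$. ∎

**Lemma (2.3).** *We have $h_\alpha(T,P\vee Q)\le h_\alpha(T,P)+h_\alpha(T,Q)$. If $Q$ is measurable with respect to the factor generated by an increasing sequence of partitions $P^{(k)}$, then $h_\alpha(T,Q)\le\sup_kh_\alpha(T,P^{(k)})$.*

*Proof.* The first claim follows by repeating and merging.

For the second, fix $\epsilon$ and $m$. Choose $k$ and $r$ such that $Q_0$ agrees with a function of $P^{(k)}_{-r},\dots,P^{(k)}_r$ outside a set of measure $\epsilon$. Take an annotation of order at least $\max(m,2r/\epsilon)$ describing $P^{(k)}$ within $\epsilon/(2r+1)$. Enlarge each interval by $r$ on both sides, staying inside $[0,N)$.

The cost is multiplied by at most $1+\epsilon$. For $r\le t<N-r$, the new view at $t$ contains the old views at $t-r,\dots,t+r$. Hence $Q$ is described within $3\epsilon$. ∎

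*Proof of A(2).* Remark (1.3) gives the statement on factors. Lemma (2.3) gives those on generators, inverse limits and joinings.

For powers, let $Q=\bigvee_{i<k}T^{-i}P$. An annotation for $(T^k,Q)$ gives one for $(T,P)$ when $[a,b)$ is replaced by $[ka,kb)$. This multiplies the cost by $k^{-\alpha}$. Conversely, take an annotation for $(T,P)$ of length $kN$, and replace $J$ by $\{j:[kj,kj+k)\cap J\ne\emptyset\}$. This interval has length between $|J|/k$ and $|J|/k+2$, and the error is multiplied by at most $k$. Hence $h_\alpha(T^k,Q)=k^\alpha h_\alpha(T,P)$. Take the supremum over $P$. ∎

### 2.2. Intervals depending on the point

A **note** is a pair $(J,u)$, where $J$ is an interval and $u$ is a finite binary word. The next lemma converts notes on random intervals into an annotation.

**Lemma (2.4).** *For each $\eta>0$ there is $m(\eta)$ with the following property. Let $(J_i,u_i)$ be a random finite list of notes with $J_i\subset[0,N)$ and $|J_i|\ge m\ge m(\eta)$. Then there is an annotation of order $m$ whose view at $t$ gives the notes with $t\in J_i$, and whose cost is at most*
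$$\frac1N\,\mathbb E\sum_i|J_i|^{1-\alpha}\big((1+\eta)|u_i|+3\log|J_i|\big)+\eta .$$

*Proof.* Let $U_J$ be the list, possibly empty, of the words $u_i$ with $J_i=J$. Give a list $(v_1,\dots,v_k)$ the weight
$$w_J(v_1,\dots,v_k)=\prod_{l\le k}|J|^{-3}2^{-(1+\eta)|v_l|}.$$
Put $C=(1-2^{-\eta})^{-1}$, and take $m(\eta)^3\ge2C$. The total weight of all lists is $(1-C|J|^{-3})^{-1}$, whose logarithm is at most $2C|J|^{-3}$. Gibbs' inequality gives
$$H(U_J)\le\mathbb E[-\log w_J(U_J)]+2C|J|^{-3}.$$
There are at most $N$ intervals of each length. So the last terms contribute at most $2C\sum_{\ell\ge m}\ell^{-2}$ to the cost, and this is less than $\eta$ if $m(\eta)$ is large. ∎

Conversely, an annotation can be converted into notes, with room for a logarithmic number of extra bits on each.

**Lemma (2.5).** *Let $h_\alpha(T,P)<c$, $\epsilon>0$ and $m\ge1$. There are an integer $N$, a fixed family $\mathcal J$ of subintervals of $[0,N)$ of length at least $m$, and random binary words $(u_J)_{J\in\mathcal J}$ of bounded length, which describe $P$ within $\epsilon$ and satisfy*
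$$\frac1N\sum_{J\in\mathcal J}|J|^{1-\alpha}\big(\mathbb E|u_J|+10\log|J|\big)<c .$$

*Proof.* Choose $c'>h_\alpha(T,P)$ and an integer $q$ with $(1+2/q)c'<c$. Take a finite-valued annotation describing $P$ within $\epsilon$, of cost less than $c'$ and of large order $m'\ge\max(m,q)$.

If $q2^j\le|J|<q2^{j+1}$, enlarge $J$ by moving its endpoints outward to multiples of $2^j$, or to $N$. This multiplies the cost by at most $1+2/q$. Let $\mathcal J$ be the family of enlarged intervals, and encode their labels by binary words with $\mathbb E|u_J|\le H(U_J)+1$.

For each $j$, the family contains $O_q(N2^{-j})$ intervals, each of length $O_q(2^j)$. The terms $1+10\log|J|$ therefore contribute
$$O_q\Big(\sum_{j:\ q2^{j+1}>m'}(j+1)2^{-\alpha j}\Big),$$
which tends to $0$ as $m'\to\infty$. ∎

*Proof of A(3).* A periodic system has $h_\alpha=0$ by (2.2), so assume that $T$ is aperiodic. Let $c$ exceed the upper limit in the statement, and fix $\epsilon,\eta>0$ and a large $m$.

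We use Rudolph's backward Vitali lemma [Ru, Theorem 3.6], as [Bu] does. It says that if almost every point is given, measurably, arbitrarily long orbit segments containing it, then one can select measurably a disjoint family of these segments covering measure at least $1-\epsilon$.

Apply it to the segments of length at least $m$ whose names are prefixes of elements of $\Sigma$. On each selected segment $J\subset[0,N)$ of the orbit of $x$, write the index of its name in $\Sigma_{|J|}$. This takes at most $c|J|^\alpha$ bits. For large $N$, these notes describe $P$ within $2\epsilon$. Their intervals are disjoint, so Lemma (2.4) bounds the cost by
$$(1+\eta)c+3\sup_{\ell\ge m}\ell^{-\alpha}\log\ell+\eta .$$
Hence $h_\alpha(T)=h_\alpha(T,P)\le c$. ∎

## 3. Abramov's formula

Both inequalities in the formula, and the statement on extensions, follow from one proposition.

**Proposition (3.1).** *Let $(X,\mu,T)$ and $(Y,\nu,S)$ be ergodic. Let $\pi:Y\to X$ and $r:Y\to\{0,1,2,\dots\}$ be measurable, with*
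$$\pi_*\nu\ll\mu,\qquad \pi(Sy)=T^{r(y)}\pi(y),\qquad 0<\rho=\int r\,d\nu<\infty .$$
*Let $R$ be a partition of $Y$ with the following property.*

> $(*)$ *For every $\epsilon>0$ there is a partition $F$ of $Y$ such that, for every $n$, there is a partition $P$ of $X$ for which some function of $(F(y),P(\pi y))$ approximates $R_0(y)\dots R_{n-1}(y)$ with mean $\bar d$-error at most $\epsilon$.*

*Then $h_\alpha(S,R)\le\rho^\alpha h_\alpha(T)$.*

The idea is to carry each label through the time change. This divides the lengths of intervals by about $\rho$ and multiplies their frequency by $\rho$, so the cost is multiplied by $\rho^\alpha$. The difficulty is that a reader at the new time $t$ must know the corresponding old time exactly. We supply it through labels on dyadic intervals. An interval of length $2^j$ needs only $O(j)$ bits, and $\sum j2^{-\alpha j}$ converges.

*Proof.* Let $c>h_\alpha(T)$, and fix $\epsilon>0$, $m\ge1$ and $0<\eta<\rho$. Put
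$$\psi_t(y)=\sum_{0\le i<t}r(S^iy),\qquad\lambda=\frac1{\rho-\eta}+\eta .$$
Then $\pi(S^ty)=T^{\psi_t(y)}\pi(y)$.

**Step 1. Choice of parameters.** Take $F$ from $(*)$. Choose a power of two $n\ge\max(m,m(\eta))$ so large that the set
$$G=\{y:\psi_k(y)\ge(\rho-\eta)k\ \text{ for all }k\ge n\}$$
has measure at least $1-\epsilon$, and that
$$n^{-\alpha}\log\#F+\sum_{2^j>n}2^{-\alpha j}\log\big(e(1+\rho2^j)\big)<\eta. \tag{3.2}$$
Take $P$ from $(*)$ for this $n$. Apply Lemma (2.5) to $P$, with error $\epsilon/(n\rho)$ and intervals of length at least $\max(32,\lambda,n/\eta)$. We get a length $N_0$ and words $u_J(x,\omega)$.

Choose $s$ uniformly in $[0,N_0)$, independently of $(y,\omega)$. Repeat these notes on all the blocks $[s+kN_0,s+(k+1)N_0)$, $k\in\mathbb Z$, of the orbit of $x=\pi y$. We call them the *old notes*. The *weight* of an old note $(J,u_J)$ is $|J|^{1-\alpha}(|u_J|+10\log|J|)$.

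Let $N\to\infty$ through powers of two. We claim that:

(a) the expected total weight of the old notes meeting $[0,\psi_N]$ is at most $(\rho c+o(1))N$;

(b) the expected number of times in $[0,\psi_N]$ at which the old guess of $P$ is wrong is at most $(\epsilon/n+o(1))N$.

Indeed, let $W(x)$ be the total weight of the block starting at $x$, averaged over $\omega$. It is bounded and $\int W\,d\mu<cN_0$. After averaging over $s$ and $\omega$, the quantity in (a) is at most
$$\frac1{N_0}\sum_{-N_0<j\le\psi_N(y)}W(T^j\pi y).$$
Divided by $N$, this tends to $\rho N_0^{-1}\int W\,d\mu$ for $\nu$-almost every $y$, by the ergodic theorem for $S$ and $T$ and because $\pi_*\nu\ll\mu$. The convergence holds in $L^1$, since $\psi_N/N$ is uniformly integrable. The proof of (b) is the same.

**Step 2. The clock.** On $[0,N)$ write $s$. On each interval $[t,t+n)\subset[0,N)$ with $n\mid t$ write $F(S^ty)$. On each dyadic interval $[a,a+2^j)\subset[0,N)$ with $2^j>n$ write
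$$\psi_{a+2^{j-1}}-\psi_a .$$
A random non-negative integer of mean $M$ has entropy at most $\log(e(1+M))$. By (3.2), these labels cost at most $\eta+o(1)$.

If $n\mid t$, then $\psi_t$ is the sum of the last labels over the dyadic intervals having $t$ in their right half. So every reader in $[t,t+n)$ knows $s$, $\psi_t$ and $F(S^ty)$.

**Step 3. Moving the old notes.** Call $t\in[0,N)$ *good* if $n\mid t$ and $S^ty\in G$. For good $t<t'$,
$$\psi_{t'}-\psi_t\ge(\rho-\eta)(t'-t)>0. \tag{3.3}$$
Given an old note $(J,u_J)$, let $J'$ be the smallest interval containing all the $[t,t+n)$ with $t$ good and $\psi_t\in J$. If there is no such $t$, discard the note. By (3.3),
$$n\le|J'|\le\frac{|J|}{\rho-\eta}+n\le\lambda|J| .$$
On $J'$ write a self-delimiting header giving $|J|$ and the residue of $\min J$ modulo $|J|$, followed by $u_J$. The header takes at most $3\log|J|+5\le4\log|J|$ bits. Also $3\log|J'|\le6\log|J|$. By Lemma (2.4) and (a), these notes give an annotation of order $n$ and of cost at most
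$$(1+\eta)\lambda^{1-\alpha}\rho c+\eta+o(1).$$
Merge it with the clock.

**Step 4. Reading.** Let $t$ be good. Since $\psi$ is non-decreasing, a reader in $[t,t+n)$ sees exactly the notes coming from the old intervals $J$ that contain $\psi_t$. Each such $J$ is determined by its header and $\psi_t$. The reader can therefore make the old guess at time $\psi_t$, which is a guess of $P(\pi S^ty)$. Together with $F(S^ty)$, this gives by $(*)$ a guess of $R_t\dots R_{t+n-1}$.

There are three sources of error. Blocks that are not good contribute at most $\epsilon$, and so does the approximation in $(*)$. By (3.3), distinct good times have distinct images $\psi_t$. So each wrong old guess spoils at most $n$ symbols, and by (b) these contribute at most $\epsilon+o(1)$.

Thus $R$ is described within $3\epsilon+o(1)$, at cost at most $(1+\eta)\lambda^{1-\alpha}\rho c+2\eta+o(1)$. As $\eta\to0$, this bound tends to $\rho^\alpha c$. ∎

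*Proof of A(4).* We apply the proposition three times, each time to an arbitrary partition $R$.

*Inducing.* Take $S=T_A$, with $\pi$ the inclusion and $r$ the return time, so that $\rho=1/\mu(A)$. For $(*)$, take $F$ trivial and let $P$ consist of $X\setminus A$ and the atoms of $\bigvee_{t<n}S^{-t}R$. We get $h_\alpha(T_A)\le\mu(A)^{-\alpha}h_\alpha(T)$.

*Towers.* Now let $T$ play the role of $S$, and $T_A$ that of $T$. Put $\ell(y)=\min\{k\ge0:T^{-k}y\in A\}$, $\pi(y)=T^{-\ell(y)}y$ and $r=1_A\circ T$, so that $\rho=\mu(A)$. For $(*)$, choose $L$ with $\mu(\ell\ge L)<\epsilon$. Let $F$ record $\min(\ell,L)$, and let $P$ record the $R$-name of length $L+n$, under $T$, of a point of $A$. We get $h_\alpha(T)\le\mu(A)^\alpha h_\alpha(T_A)$.

*Isometric extensions.* Let $S(x,z)=(Tx,\phi_xz)$ be ergodic on $X\times M$, where $M$ is a compact metric space and the $\phi_x$ are isometries. Take the projection for $\pi$, and $r=1$. Choose functions $g_a$, $a\in R$, uniformly Lipschitz in $z$, with $\sum_a\|g_a-1_a\|_1<\epsilon/2$. Let $F$ come from a partition of $M$ into small cells, and let $z^*$ be a fixed point in the cell of $z$. If the cells are small enough, then for all $t$,
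$$\sum_a\big|g_a(S^t(x,z))-g_a(S^t(x,z^*))\big|<\epsilon/2 .$$
At time $t$, guess an atom $a$ maximizing $g_a(S^t(x,z^*))$. A wrong guess forces $\sum_a|g_a(S^t(x,z^*))-1_a(S^t(x,z))|\ge1$, which has probability at most $\epsilon$. Let $P(x)$ record these guesses for all $t<n$ and all cells. Then $(*)$ holds, and $h_\alpha(S)\le h_\alpha(T)$.

The reverse inequality holds because $T$ is a factor of $S$. Distal extensions follow by transfinite induction and continuity under inverse limits. ∎

## 4. The Pinsker factor

### 4.1. Cheap functions

Call $f\in L^2(\mu)$ **cheap** if, for all $\epsilon$ and $m$, there are an annotation $\mathcal U$ of order $m$ and cost at most $\epsilon$, and functions $\hat f_t$ of $\mathcal U(t)$, such that
$$\frac1N\sum_{t<N}\mathbb E|f\circ T^t-\hat f_t|^2\le\epsilon .$$

Lemma (2.3) shows that $\Pi_\alpha(T)$ is an invariant $\sigma$-algebra and that every partition measurable with respect to it has zero $\alpha$-entropy. This proves B(1).

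**Lemma (4.1).** *The cheap functions are exactly those of $L^2(\Pi_\alpha(T))$.*

*Proof.* By repeating and merging, the cheap functions form a linear subspace. It is closed and contains the indicators of the sets in $\Pi_\alpha(T)$.

Conversely, let $f$ be cheap. We may assume that it is real. Let $a$ satisfy $\mu(f=a)=0$. Guess whether $f\circ T^t>a$ by testing whether $\operatorname{Re}\hat f_t>a$. The mean error is at most $\mu(|f-a|\le\delta)+\epsilon/\delta^2$, for any $\delta>0$. Hence $\{f>a\}\in\Pi_\alpha(T)$. Such sets generate the $\sigma$-algebra of $f$. ∎

### 4.2. Joinings and products

*Proof of B(2).* Fix a joining, let $g$ be cheap for $S$, and put $f(x)=\mathbb E[g(y)\mid x]$. Given $x$, sample $y_1,\dots,y_k$ independently from the conditional law of $y$. By invariance of the joining,
$$\mathbb E\Big|f(T^tx)-\frac1k\sum_{i\le k}g(S^ty_i)\Big|^2\le\frac{\|g\|_2^2}k .$$
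Take an annotation for $g$ of order $m$, with cost and error at most $\epsilon$. Apply it to each $y_i$, merge the $k$ annotations and average the $k$ estimates. The cost is at most $k\epsilon$, and the error for $f$ is at most $2\|g\|_2^2/k+2\epsilon$. Taking $k$ large and then $\epsilon$ small shows that $f$ is cheap.

If $\Pi_\alpha(T)$ is trivial and $h_\alpha(S)=0$, all these conditional expectations are constant, so the joining is the product. Conversely, $T$ is not disjoint from a non-trivial factor of itself. ∎

*Proof of B(3).* The inclusion $\supset$ follows from A(2). Let $\Phi$ be bounded and cheap for $T\times S$, and let $g$ be a bounded function on the space $(Y,\nu)$ of $S$. We claim that
$$f(x)=\int\Phi(x,y)g(y)\,d\nu(y)$$
is cheap for $T$.

Sample $y_1,\dots,y_k$ with law $\nu$, independently of each other and of $x$. Apply to each $(x,y_i)$ an annotation for $\Phi$ of order $m$, with cost and error at most $\epsilon$. Let $\hat\Phi^i_t$ be its estimates, and estimate $f(T^tx)$ by
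$$\frac1k\sum_{i\le k}g(S^ty_i)\,\hat\Phi^i_t .$$
For each fixed $(y_1,\dots,y_k)$, merging gives an annotation for $T$, and this estimate is a function of its view. The mean of the cost over the $y_i$ is at most $k\epsilon$, because conditioning reduces entropy. The mean of the error is at most $2\|g\|_\infty^2(\|\Phi\|_\infty^2/k+\epsilon)$. By Markov's inequality, some $(y_1,\dots,y_k)$ makes both at most three times these bounds. This proves the claim.

It follows that $\Phi\in L^2(\Pi_\alpha(T))\otimes L^2(\nu)$. By symmetry, $\Phi\in L^2(\mu)\otimes L^2(\Pi_\alpha(S))$. The intersection of these spaces is $L^2(\Pi_\alpha(T))\otimes L^2(\Pi_\alpha(S))$. ∎

### 4.3. Singular vectors are cheap

A function with spectrum in an arc of length $\ell$ behaves like an eigenfunction for a time of order $1/\ell$. It can therefore be described by a bounded number of bits on each interval of that length, at a cost of order $\ell^\alpha$. This is how Hausdorff measure enters.

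*Proof of C(1).* Let $\|f\|_2=1$, and suppose that the spectral measure $\sigma_f$ is $\alpha$-singular. We show that $f$ is cheap.

Fix $0<\delta<1$, $m$ and a small $\eta>0$. Choose finitely many non-degenerate arcs $\Theta_i$, with $\sum|\Theta_i|^\alpha<\eta$, whose union has $\sigma_f$-measure at least $1-\delta^2$. Partition this union into Borel sets $E_i\subset\Theta_i$. Let $f_i$ be the spectral projection of $f$ on $E_i$, omitting the indices with $f_i=0$. Pick $\theta_i\in\Theta_i$, and let $n_i$ be the power of two with $\delta/2<n_i|\Theta_i|\le\delta$. If $\eta$ is small enough, all $n_i\ge m$. Put $N=\max n_i$.

For each $i$ and each multiple $s<N$ of $n_i$, round the number
$$\frac{f_i(T^sx)}{\delta\|f_i\|_2}$$
at random to a neighbouring Gaussian integer $Z_{i,s}$. Do this without bias, and independently for different $(i,s)$ given $x$. The rounding error has variance at most $1$. Write $Z_{i,s}$ on $[s,s+n_i)$. Since $\mathbb E|Z_{i,s}|^2\le\delta^{-2}+1$, its entropy is bounded by a constant $C_\delta$. The cost is at most
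$$C_\delta\sum_in_i^{-\alpha}\le C_\delta(2/\delta)^\alpha\eta .$$

Given $t$, let $s_i$ be the largest multiple of $n_i$ not exceeding $t$. With $\mathbf e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$, put
$$\hat f_t=\sum_i\mathbf e\big((t-s_i)\theta_i\big)\,\delta\|f_i\|_2\,Z_{i,s_i}.$$
The difference $f\circ T^t-\hat f_t$ has three parts.

- The function $(f-\sum f_i)\circ T^t$ has norm at most $\delta$.
- The functions $f_i\circ T^t-\mathbf e((t-s_i)\theta_i)f_i\circ T^{s_i}$ lie in orthogonal spectral subspaces and have norms at most $2\pi\delta\|f_i\|_2$.
- The rescaled rounding errors are mutually orthogonal and have norms at most $\delta\|f_i\|_2$.

So $\|f\circ T^t-\hat f_t\|_2\le(2+2\pi)\delta$. Taking $\delta$ small and then $\eta$ small shows that $f$ is cheap.

Now let $g\perp L^2(\Pi_\alpha(T))$, and let $E$ be a Borel set of zero $\alpha$-dimensional Hausdorff measure. The spectral projection $g_E$ is cheap, so $\sigma_g(E)=\langle g_E,g\rangle=0$. ∎

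## 5. A system of finite positive $\alpha$-entropy

### 5.1. Reduction to a tree

For lower bounds we need nested intervals. Let $\mathcal U$ be a finite-valued annotation of length $N\le2^K$. Cover each of its intervals $J$ by at most two dyadic subintervals of $[0,2^K)$ of length less than $2|J|$, and copy the label onto both. This gives labels $(U'_J)$ indexed by the dyadic subintervals of $[0,2^K)$, with
$$\sum_J|J|^{1-\alpha}H(U'_J)\le4N\operatorname{cost}(\mathcal U). \tag{5.1}$$
Let $V_J$ be the tuple of labels on the dyadic intervals containing $J$, and $V_J^+$ the tuple on those strictly containing $J$. Thus $V_J=(V_J^+,U'_J)$. The tuple $V(t)=V_{\{t\}}$ determines $\mathcal U(t)$. We write $I(\,\cdot\,;\,\cdot\,)$ for mutual information.

### 5.2. Definition of the example

The example reads independent bits at an address formed by a proportion $\alpha$ of the binary digits of time.

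Choose $D\subset\{0,1,2,\dots\}$ with $\#(D\cap[0,j))=\lfloor\alpha j\rfloor$ for all $j$. Let $\Gamma$ be the group of finitely supported maps $D\to\mathbb Z/2\mathbb Z$, and $\Gamma_j$ the subgroup of those supported in $[0,j)$. For a $2$-adic integer $z$ with digits $z_i$, put
$$\gamma_t(z)=\big((z+t)_i-z_i\bmod2\big)_{i\in D}.$$
This belongs to $\Gamma$ for almost every $z$. On $\mathbb Z_2\times\{0,1\}^\Gamma$, with the product of Haar measure and the fair Bernoulli measure, define
$$T(z,\xi)=\big(z+1,\ \xi(\cdot+\gamma_1(z))\big).$$

As $t$ runs through an interval $J$ of length $2^j$, the digits of $z+t$ of index at least $j$ change at most once. On each of the two resulting pieces, $t$ is determined by the first $j$ digits of $z+t$, and $\gamma_t(z)$ prescribes $\lfloor\alpha j\rfloor$ of them. So, for every $\gamma\in\Gamma$,
$$\#\{t\in J:\gamma_t(z)=\gamma\}\le2\cdot2^{j-\lfloor\alpha j\rfloor}\le4|J|^{1-\alpha}. \tag{5.2}$$

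**Proposition (5.3).** *$T$ is ergodic and $1/16\le h_\alpha(T)\le2$.*

*Proof. Ergodicity.* Let $f(z,\xi)=g(z)\Phi(\xi)$, where $g$ is bounded and $\Phi$ has mean zero and depends only on $\xi|_{\Gamma_r}$. Only the $z$ with $\gamma_t(z)\in\Gamma_r$ contribute to $\langle f\circ T^t,f\rangle$. By (5.2), the average of these correlations over $t<2^j$ tends to $0$. So $f$ is orthogonal to the invariant functions. Such $f$ span the orthocomplement of $L^2(\mathbb Z_2)$, and the odometer is ergodic.

*Upper bound.* Let $P^{(r)}$ record $z\bmod2^r$ and $\xi|_{\Gamma_r}$. These partitions increase and generate. Let $j\ge r$ and $t<2^j$. Then $\gamma_t(z)=a_t+b_t$, where $a_t\in\Gamma_j$ depends only on $z\bmod2^j$, while $b_t$ is $0$ before the carry into digit $j$ and a fixed element $b(z)$ afterwards. So the $P^{(r)}$-name of length $2^j$ is determined by $z\bmod2^j$ and the restrictions of $\xi$ and $\xi(\cdot+b(z))$ to $\Gamma_j$. These take at most $j+2\cdot2^{\alpha j}$ bits. Apply (2.2) and Lemma (2.3).

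*Lower bound.* Let $P$ record $\xi(0)$, so that $P_t=\xi(\gamma_t(z))$. Let $\mathcal U$ be finite-valued and describe $P$ within $\epsilon\le1/2$. Fix an enumeration of $\Gamma$, and let $\xi_{<\gamma}$ denote the bits preceding $\xi(\gamma)$.

Work conditionally on $z$. Since the bits are independent, the chain rule gives, for $\gamma=\gamma_t(z)$,
$$I(P_t;V(t))\le I\big(\xi(\gamma);V(t)\mid\xi_{<\gamma}\big)=\sum_{J\ni t}I\big(\xi(\gamma);U'_J\mid\xi_{<\gamma},V_J^+\big).$$
For fixed $J$, the last terms, summed over all $\gamma\in\Gamma$, give at most $H(U'_J)$. When we sum over $t$, each pair $(J,\gamma)$ occurs at most $4|J|^{1-\alpha}$ times by (5.2). Integrating over $z$ and using (5.1), we get
$$\sum_{t<N}I(P_t;V(t)\mid z)\le16N\operatorname{cost}(\mathcal U).$$
Since $H(P_t\mid z)=1$, inequality (2.1) shows that the left side is at least $N(1-H_2(\epsilon)-\epsilon)$. Let $\epsilon\to0$. ∎

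*Proof of A(5).* By A(4), a tower of constant height $k$ over this system divides its $\alpha$-entropy by $k^\alpha$. Inducing then multiplies it by any prescribed factor at least $1$. ∎

## 6. Gaussian systems

The lower bound of section 5 used the fact that each symbol is a coordinate of an independent family. A Gaussian process instead reads non-orthogonal linear forms of such a family. We replace the enumeration of coordinates by a gradual removal of noise.

### 6.1. An information inequality on a tree

In this subsection information is measured with natural logarithms, which does not affect the lemma. We use the formula of Guo, Shamai and Verdú [GSV]. If $Y$ is a square-integrable random vector and $W$ is an independent standard Gaussian vector, then for $\tau>0$,
$$I(Y;\sqrt\tau\,Y+W)=\frac12\int_0^\tau\mathbb E\big|Y-\mathbb E[Y\mid\sqrt s\,Y+W]\big|^2ds. \tag{6.1}$$

**Lemma (6.2).** *Let $Z$ be a standard Gaussian vector in $\mathbb R^d$, and let $p_t$, $0\le t<2^K$, be orthogonal projections of $\mathbb R^d$. Let $(U'_J)$ be finite-valued labels on the dyadic subintervals of $[0,2^K)$, jointly distributed with $Z$ in any way. With the notation of 5.1,*
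$$\sum_tI\big(V(t);p_tZ\big)\le\sum_J\Big\|\sum_{t\in J}p_t\Big\|\,H(U'_J).$$

*Proof.* Let $W$ be a standard Gaussian vector independent of $Z$ and the labels, and put $Z_s=\sqrt s\,Z+W$. For a tuple $V$ of labels, define
$$\Delta_s(V)=\mathbb E[Z\mid Z_s,V]-\mathbb E[Z\mid Z_s].$$
Given $Z$, the variables $V$ and $Z_\tau$ are independent. Hence $I(V;Z_\tau)=I(Z;Z_\tau)-I(Z;Z_\tau\mid V)$. Apply (6.1) to $Z$ and to its conditional laws given $V$, and subtract. By Pythagoras' theorem,
$$I(V;Z_\tau)=\frac12\int_0^\tau\mathbb E|\Delta_s(V)|^2ds. \tag{6.3}$$

Let $p$ be an orthogonal projection. Because $Z$ is standard Gaussian,
$$p\,\mathbb E[Z\mid Z_s]=\frac{\sqrt s}{1+s}\,pZ_s=\mathbb E[pZ\mid pZ_s].$$
So the analogue of $\Delta_s(V)$ for the vector $pZ$ is $\mathbb E[p\Delta_s(V)\mid pZ_s,V]$. Formula (6.3) for $pZ$ and Jensen's inequality give
$$I(V;pZ_\tau)\le\frac12\int_0^\tau\mathbb E|p\Delta_s(V)|^2ds. \tag{6.4}$$

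Put $\delta_{s,J}=\Delta_s(V_J)-\Delta_s(V_J^+)$. Fix $s$ and $t$. As $J$ runs through the dyadic intervals containing $t$, from the largest to the smallest, the $\delta_{s,J}$ are martingale differences with sum $\Delta_s(V(t))$. Therefore
$$\sum_t\mathbb E|p_t\Delta_s(V(t))|^2=\sum_J\sum_{t\in J}\mathbb E|p_t\delta_{s,J}|^2\le\sum_J\Big\|\sum_{t\in J}p_t\Big\|\,\mathbb E|\delta_{s,J}|^2 .$$
By the same orthogonality and (6.3),
$$\frac12\int_0^\tau\mathbb E|\delta_{s,J}|^2ds=I(V_J;Z_\tau)-I(V_J^+;Z_\tau)\le H(U'_J).$$
With (6.4), this proves the stated inequality with $p_tZ_\tau$ in place of $p_tZ$. As $\tau\to\infty$, we have $p_tZ_\tau/\sqrt\tau\to p_tZ$. Lower semicontinuity of mutual information under convergence in law completes the proof. ∎

### 6.2. Proof of Theorem C(2)

The factor $G_{\sigma_{\alpha s}}$ is generated by functions with $\alpha$-singular spectral measure. By section 4.3 it has zero $\alpha$-entropy. In view of B(3), it remains to prove the following.

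**Claim (6.5).** *If $\sigma$ is $\alpha$-continuous, then $\Pi_\alpha(G_\sigma)$ is trivial.*

*Proof.* Write $T=G_\sigma$, and let $\mathcal H$ be the real closed linear span of the Gaussian process. Call $\xi\in\mathcal H$ *regular* if there is a constant $C$ with $\sigma_\xi(\Theta)\le C|\Theta|^\alpha$ for all arcs $\Theta$. The regular vectors form a linear subspace.

**Step 1. Regular vectors are dense.** For any finite measure, the set of points where its upper $\alpha$-density is infinite has zero $\alpha$-dimensional Hausdorff measure [RT]. Let $\xi\in\mathcal H$. Its spectral measure is $\alpha$-continuous, so the symmetric sets
$$E_C=\{\theta:\sigma_\xi([\theta-r,\theta+r])\le Cr^\alpha\ \text{ for all }r>0\}$$
increase to a set of full $\sigma_\xi$-measure. The spectral projections of $\xi$ on $E_C$ are real and regular, and they converge to $\xi$.

By Gram–Schmidt, $\mathcal H$ has an orthonormal basis $\xi_1,\xi_2,\dots$ of regular vectors. Fix $k$ and put $\Xi=(\xi_1,\dots,\xi_k)$. Let $p_t$ be the orthogonal projection onto the span of $\xi_1\circ T^t,\dots,\xi_k\circ T^t$.

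**Step 2. There is $C_k$ such that $\|\sum_{t\in J}p_t\|\le C_k|J|^{1-\alpha}$ for every interval $J$.** This is the usual large sieve estimate. Let $n=|J|$ and $q(\theta)=\sum_{t<n}a_t\mathbf e(t\theta)$. Cut the circle into $n$ equal arcs. On each arc $\Theta$,
$$\sup_\Theta|q|^2\le n\int_\Theta|q|^2+2\int_\Theta|qq'| .$$
Sum over the arcs, using $\|q'\|_2\le2\pi n\|q\|_2$ and the regularity of $\xi_i$. We obtain
$$\Big\|\sum_{t<n}a_t\,\xi_i\circ T^t\Big\|_2^2=\int|q|^2d\sigma_{\xi_i}\le C(1+4\pi)\,n^{1-\alpha}\sum_t|a_t|^2 .$$
This bounds the norm of the Gram matrix of $(\xi_i\circ T^t)_{t\in J}$, which is also the norm of the sum of the projections onto these vectors. Now sum over $i\le k$.

**Step 3. Conclusion.** Let $\mathcal U$ be a finite-valued annotation of length $N\le2^K$. Let $Z$ be the Gaussian vector formed by an orthonormal basis of the span of the $\xi_i\circ T^t$, for $i\le k$ and $t<2^K$. Then $p_tZ$ and $\Xi\circ T^t$ determine each other. Lemma (6.2), Step 2 and (5.1) give
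$$\frac1N\sum_{t<N}I\big(\mathcal U(t);\Xi\circ T^t\big)\le4C_k\operatorname{cost}(\mathcal U). \tag{6.6}$$

Let $A\in\Pi_\alpha(T)$ and $P=\{A,X\setminus A\}$. Choose $\mathcal U$ of cost at most $\epsilon$ describing $P$ within $\epsilon$. For each $t$,
$$I(P;\Xi)=I(P_t;\Xi\circ T^t)\le I\big(\mathcal U(t);\Xi\circ T^t\big)+H(P_t\mid\mathcal U(t)).$$
Averaging over $t$ and using (6.6) and (2.1), we get $I(P;\Xi)\le4C_k\epsilon+H_2(\epsilon)+\epsilon$. Since $\epsilon$ is arbitrary, $A$ is independent of $(\xi_1,\dots,\xi_k)$ for every $k$. The $\xi_i$ generate $\mathcal B$, so $\mu(A)\in\{0,1\}$. ∎

Hence $\Pi_\alpha(G_\sigma)$ is the factor $G_{\sigma_{\alpha s}}$. In particular, $h_\alpha(G_\sigma)=0$ exactly when $\sigma$ is $\alpha$-singular. This gives $\dim G_\sigma=\dim_H\sigma$ and completes the proof of Theorem C. ∎
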